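# Blow-up of all localized solutions of the 3D Schrödinger equation with nonlinearity $|u|^2$, and the sharp lifespan

Claude

*Autonomous unpublished manuscript*

**Abstract.** Whether small, smooth, localized solutions of $i\partial_tu+\Delta u=|u|^2$ on $\mathbb R^3$ are global has been open since the almost global existence theorem of Ginibre and Hayashi. We prove that every nonzero datum in $L^1\cap L^2$ blows up in both time directions. For data $\varepsilon f$, the logarithm of the lifespan $T_\varepsilon$ has order $\varepsilon^{-2}$, and for radial $f$ we show $\varepsilon^2\log T_\varepsilon\to 64\,\|f\|_{\dot H^{-1/2}}^{-2}$. These results extend to large potentials without eigenvalues or resonances. We also show that the Strauss exponent is the threshold for small data blow-up of $i\partial_tu+\Delta u=|u|^p$ in every dimension.

## 1. Introduction

We study
$$i\partial_tu-Hu=|u|^2,\qquad H=-\Delta+V,\qquad x\in\mathbb R^3,\tag{1.1}$$
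under the following assumption.

**(V)** $V$ is real and $C^1$, $\nabla V$ is bounded, and $|V(x)|\le C(1+|x|)^{-3-\nu}$ for some $\nu>0$. The operator $H$ has no eigenvalues and no zero-energy resonance.

This includes $V=0$ and the large potentials of Pusateri and Soffer [PS]. Their sign convention is obtained from (1.1) by $u\mapsto-\bar u$.

For $u_0\in L^2$, let $(-T_-(u_0),T_+(u_0))$ be the maximal interval of existence. At a finite endpoint, $\|u(t)\|_2\to\infty$.

### Previous results

The Strauss exponent $p_S(n)$ is the positive root of
$$\gamma(p):=2+(n+2)p-np^2.$$
Strauss [S] proved small data global existence for nonlinearities of order $p>p_S(n)$. Since $p_S(3)=2$, quadratic equations in $\mathbb R^3$ are critical.

For $u^2$ and $\bar u^2$, small localized solutions are global, by Hayashi–Naumkin [HN] and Germain–Masmoudi–Shatah [GMS]. Bejenaru–Borges–Chan [BBC] recently reached small data in $\dot H^{-1/2}$. With a large potential, $\bar u^2$ was treated by Germain–Hani–Walsh [GHW] and $u^2$ in [PS].

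The remaining nonlinearity $|u|^2$ is recorded as open, even for $V=0$, in [PS], [GLS] and, in October 2026, [BBC]. The best known results are the following.

- Ginibre–Hayashi [GH] proved almost global existence.
- Global existence holds if the nonlinearity is weakened at low frequency (Wang [W], Su [Su]), or if $-\Delta$ is replaced by $|\nabla|^\alpha$ with $1<\alpha<2$ (Guo–Liu–Song [GLS]).
- For $|u|^p$ on $\mathbb R^n$, small integrable data can blow up when $p\le1+2/n$ (Ikeda–Wakasugi [IW]). For larger $p$, small data blow-up was known for slowly decaying data. For (1.1) with $V=0$, these have tails $|x|^{-k}$ with $k<2$ (Ikeda–Inui [II]).
- For $p<p_S(n)$, Miyazaki–Sobajima [MS] excluded nontrivial scattering states; see also [GMT].

### New results

**Theorem 1.** Assume (V).

(a) If $u\in L^2_{\rm loc}(\mathbb R\times\mathbb R^3)$ solves (1.1) in distributions, then $u=0$.

(b) If $0\ne u_0\in L^2$ and $(\operatorname{Im}u_0)_+\in L^1$, then $T_+(u_0)<\infty$. In particular, every nonzero $u_0\in L^1\cap L^2$ blows up in both time directions.

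**Theorem 2.** Assume (V). Let $0\neq f\in L^1\cap H^1$ and $\mathcal E=\|H^{-1/4}f\|_2^2$. Then
$$0<\liminf_{\varepsilon\to0}\varepsilon^2\log T_\pm(\varepsilon f)\le\limsup_{\varepsilon\to0}\varepsilon^2\log T_\pm(\varepsilon f)\le\frac{64}{\mathcal E}.$$
If $V$ and $f$ are radial, then $\displaystyle\lim_{\varepsilon\to0}\varepsilon^2\log T_\pm(\varepsilon f)=64/\mathcal E$.

**Theorem 3.** Consider $i\partial_tu+\Delta u=|u|^p$ on $\mathbb R^n$, with $n\geq1$ and $p>1$. Put $p_L=p_S(n)$ for $n\le5$ and $p_L=n/(n-2)$ for $n\ge6$.

(a) A nonzero distributional solution in $L^p_{\rm loc}(\mathbb R\times\mathbb R^n)$ exists if and only if $p>p_L$.

(b) If $1+2/n\le p<p_S(n)$ and $0\ne f\in L^1\cap L^2$, then $T_\pm(\varepsilon f)\le C\varepsilon^{-4p(p-1)/\gamma(p)}$ for small $\varepsilon>0$.

All these equations have the symmetry $u(t)\mapsto\bar u(-t)$, so we only discuss $T_+$. By this symmetry and Theorem 3(a), every nonzero real $L^2$ datum blows up in both directions when $p\le p_L$. Thus arbitrarily small $C_c^\infty$ data blow up for all $1<p<p_S(n)$ in every dimension, and for $p=p_S(n)$ when $n\le5$.

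We do not settle the endpoint $p=p_S(n)$ for $n\ge6$, nor the existence of the limit in Theorem 2 for nonradial data.

**Remarks.** The spectral assumption cannot be dropped. If $u>0$ is smooth and equals $2|x|^{-2}$ for $|x|\ge1$, then $u$ is a stationary $L^2$ solution for $V=\Delta u/u-u\in C_c^\infty$. Some condition on $u_0$ is also needed in Theorem 1(b), since forward global solutions can be built from final data [GNT].

### The mechanism

Here is the heuristic behind the proofs. Integrated in time, the density $|u|^2$ of a radial outgoing wave leaves a tail $-i\varepsilon^2a|x|^{-2}$ with $a=\mathcal E/8\pi$. This tail disperses in turn, and its density adds to the tail at larger radii with the same sign. In the variable $s=\varepsilon^2\log|x|$ one finds $a'=\frac\pi4a^2$. This blows up at $s=32/\mathcal E$, and the corresponding time is $t\approx|x|^2$.

Theorem 1 is an analogue of John's theorem [J] for wave equations. Self-similar linear solutions were used as test functions for critical wave equations in [ZH] and [ISW]. We borrow that idea, using the fact that $e^{it\Delta}|x|^{-1}$ has positive real part. Section 7.2 uses the test-function mechanism of [MS]. The weak-type summations in Sections 5 and 6 follow a device of Bourgain [B].

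## 2. Preliminaries

Write $r=|x|$, $\langle t\rangle=1+|t|$ and $L=i\partial_t-H$. The Fourier transform is unitary, and $n=3$ until Section 7. For $t>0$ set
$$\mathcal M[b](t,x)=(2it)^{-n/2}e^{i|x|^2/4t}\,b(x/2t).$$
For each $t$ this map is unitary on $L^2$. Direct computation gives
$$\|e^{it\Delta}g-\mathcal M[\hat g]\|_2=\|(e^{i|x|^2/4t}-1)g\|_2,\qquad(i\partial_t+\Delta)\mathcal M[b]=(2t)^{-2}\mathcal M[\Delta b].\tag{2.1}$$
For $n=3$ and $\omega\in S^2$, the substitution $k=r/2t$ gives
$$\int_0^\infty|\mathcal M[b](t,r\omega)|^2dt=\frac1{2r^2}\int_0^\infty k\,|b(k\omega)|^2dk.\tag{2.2}$$

**Linear theory.** We quote two results valid under (V). The first is the dispersive estimate of Goldberg and Schlag [GS]:
$$\|e^{-itH}\|_{L^{q'}\to L^q}\lesssim|t|^{-3(1/2-1/q)},\qquad2\le q\le\infty.\tag{2.3}$$
It implies the Strichartz estimates [KT]. By real interpolation, it also holds from $L^{q',\infty}$ to $L^{q,\infty}$ for $2<q<\infty$.

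The second is asymptotic completeness [A]. There is a unitary map $f\mapsto f_+$, intertwining $H$ with $-\Delta$, such that $\|e^{-itH}f-e^{it\Delta}f_+\|_2\to0$ as $t\to+\infty$. Hence
$$\|e^{-itH}f-\mathcal M[\hat f_+](t)\|_2\to0,\qquad\mathcal E=\int|\hat f_+(\xi)|^2|\xi|^{-1}d\xi.\tag{2.4}$$
For $f\in L^1\cap L^2$, (2.3) and (2.4) give $\hat f_+\in L^\infty$, so $\mathcal E<\infty$.

**Lemma 4.** There is $h\in C^2$ with $Hh=0$, $h\approx1$, $h(x)\to1$ at infinity, and $|\nabla h|\lesssim(1+r)^{-2}$. Moreover,
$$\|v\|_6\lesssim\|H^{1/2}v\|_2\lesssim\|\nabla v\|_2.\tag{2.5}$$

*Proof.* Let $K=(-\Delta)^{-1}V$. Then $|Kg|\lesssim(1+r)^{-1}\|g\|_\infty$ and $|\nabla Kg|\lesssim(1+r)^{-2}\|g\|_\infty$. So $K$ is compact on $C_0(\mathbb R^3)$. A nonzero element of $\ker(1+K)$ would be a zero-energy eigenfunction or resonance, so $1+K$ is invertible. The function $h=1-(1+K)^{-1}K1$ satisfies $h=1-Kh$. This gives all the stated properties of $h$ except the lower bound.

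The negative part $h_-$ has compact support. Testing $Hh=0$ against it gives $\int|\nabla h_-|^2+Vh_-^2=0$. Since $H\ge0$ has trivial kernel, $h_-=0$. The strong maximum principle gives $h>0$, hence $h\approx 1$.

Finally, $\|H^{1/2}v\|_2^2=\int h^2|\nabla(v/h)|^2$. The Sobolev and Hardy inequalities now give (2.5). ∎

**Local theory.** On a time interval $I$,
$$\|vw\|_{L^{8/5}L^{4/3}}\le|I|^{1/4}\|v\|_{L^\infty L^2}\|w\|_{L^{8/3}L^4}.\tag{2.6}$$
The standard Strichartz contraction [T] therefore gives a unique maximal solution in $C_tL^2\cap L^{8/3}_{t,\rm loc}L^4$. It also gives $c_0>0$ such that, whenever $|t-t_0|^{1/4}\|u(t_0)\|_2\le c_0$, the solution exists at time $t$ and
$$\|u(t)-e^{-i(t-t_0)H}u(t_0)\|_2\le C|t-t_0|^{1/4}\|u(t_0)\|_2^2\le\tfrac12\|u(t_0)\|_2.\tag{2.7}$$
Applying (2.6) to the differentiated equation shows that $H^1$ regularity persists.

We will use the continuation criterion
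$$T_+<\infty\ \Longrightarrow\ \sup_{0\le t<T_+}\|u(t)\|_{L^{3,\infty}}=\infty.\tag{2.8}$$
Indeed, $L^{3,\infty}\subset L^2+L^\infty$. If the supremum is finite, regard $\bar u$ as a potential in $Lu=\bar u\,u$. By (2.6), $\|u\|_2$ then grows by at most a fixed factor on intervals of a fixed length, so it cannot blow up.

Finally, let $\phi\in C^2_c([t_0,T_+)\times\mathbb R^3)$. Multiplying (1.1) by $\bar\phi$, integrating and taking real parts gives
$$\iint_{t>t_0}|u|^2\operatorname{Re}\phi=\operatorname{Re}\iint_{t>t_0}u\,\overline{L\phi}+\operatorname{Im}\int u(t_0)\overline{\phi(t_0)}\,dx.\tag{2.9}$$
For a distributional solution on $\mathbb R\times\mathbb R^3$, the same identity holds over all times, without the last term.

## 3. Proof of Theorem 1

For $\lambda\ge1$ put
$$z=\lambda^2+it,\qquad\rho=(|z|^2+r^4)^{1/4},\qquad\Psi_\lambda=\frac1r\operatorname{erf}\Big(\frac r{2\sqrt z}\Big)=\frac2\pi\int_0^\infty e^{-zk^2}\frac{\sin kr}{kr}\,dk.\tag{3.1}$$
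The function $\Psi_\lambda$ is smooth, solves $(i\partial_t+\Delta)\Psi_\lambda=0$, and is real at $t=0$.

**Lemma 5.** On $\mathbb R\times\mathbb R^3$, uniformly in $\lambda$,
$$\operatorname{Re}\Psi_\lambda\approx|\Psi_\lambda|\approx\rho^{-1},\qquad|\nabla\Psi_\lambda|\lesssim r|z|^{-1/2}\rho^{-2},\qquad|r\Psi_\lambda-1|\lesssim|z|^{1/2}/r.$$

*Proof.* Let $\zeta=r/(2\sqrt z)$, so $|\arg\zeta|\le\pi/4$. Then
$$|1-\operatorname{erf}\zeta|=\frac2{\sqrt\pi}\Big|\int_0^\infty e^{-(\zeta+s)^2}ds\Big|\le\frac2{\sqrt\pi}\int_0^\infty e^{-s^2-\sqrt2|\zeta|s}ds.$$
The right side is at most $1-c\min(|\zeta|,1)$, and at most $C/|\zeta|$. Also $|\operatorname{erf}\zeta|\lesssim\min(|\zeta|,1)$. This proves the first and third claims.

For $r^2\le|z|$, the gradient bound follows from the power series of $\operatorname{erf}$. For $r^2\ge|z|$, it follows from $r\partial_r\Psi_\lambda=-\Psi_\lambda+(\pi z)^{-1/2}e^{-r^2/4z}$. ∎

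**Lemma 6.** Let $p>1$. Suppose $Z_j>0$ is nondecreasing and $Z_j^p\le Cj^\theta(Z_j-Z_{j-1})$ for all large $j$. Then $\theta>1$ and $Z_j\lesssim j^{(\theta-1)/(p-1)}$.

*Proof.* We have $Z_{j-1}^{1-p}-Z_j^{1-p}\ge(p-1)Z_j^{-p}(Z_j-Z_{j-1})\gtrsim j^{-\theta}$. Summing gives $Z_j^{1-p}\gtrsim\sum_{i>j}i^{-\theta}$. ∎

*Proof of Theorem 1.* In case (a), integrals are over $\mathbb R\times\mathbb R^3$ and we set $M=0$. In case (b), suppose $T_+=\infty$, integrate over $t>0$, and set $M=\int(\operatorname{Im}u_0)_+$. We first prove
$$\iint|u|^2\le CM.\tag{3.2}$$

Fix a smooth nonincreasing $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. With $R=2^j\lambda$, set
$$\chi_j=\chi(\rho/R),\qquad A_j=\{R\le\rho\le2R\},\qquad Z_j=\iint|u|^2h\chi_j^4\operatorname{Re}\Psi_\lambda.$$
The sequence $Z_j$ is nondecreasing. Since $\chi_{j-1}=0$ on $A_j$,
$$R^{-1}\iint_{A_j}|u|^2\chi_j^4\lesssim Z_j-Z_{j-1}.$$

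We apply (2.9) to $\phi=h\chi_j^4\Psi_\lambda$. Since $Hh=0$, we have $L\phi=2\chi_j^4\nabla h\cdot\nabla\Psi_\lambda+e_j$, where
$$e_j=h\Psi_\lambda(i\partial_t+\Delta)\chi_j^4+2\nabla(h\Psi_\lambda)\cdot\nabla\chi_j^4.$$
Note that $|\nabla\rho|\le r/\rho$ and $|\partial_t\rho|+|\nabla^2\rho|\lesssim1/\rho$. Lemmas 4 and 5 then give $|e_j|\lesssim\mathbf 1_{A_j}\chi_j^2R^{-2}|z|^{-1/2}$. For $j\geq1$,
$$\iint_{A_j}R^{-3}|z|^{-1}\lesssim\int_{|t|\le4R^2}\frac{dt}{|z|}\lesssim j.$$
By Cauchy–Schwarz, $\iint|ue_j|\lesssim\sqrt{j(Z_j-Z_{j-1})}$.

For the other term,
$$\iint|\nabla h|^2|\nabla\Psi_\lambda|^2\rho\lesssim\int_{\mathbb R}\frac1{|z|}\int_0^\infty\frac{dr}{\rho^3}\,dt\lesssim\int_{\mathbb R}\frac{dt}{|z|^2}\lesssim\lambda^{-2}.\tag{3.3}$$
So it contributes at most $C\lambda^{-1}Z_j^{1/2}\le\frac12Z_j+C\lambda^{-2}$. Since $0\le\phi(0)\lesssim1/\lambda$, the data term is at most $CM/\lambda$. Therefore
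$$Z_j\le D+C\sqrt{j(Z_j-Z_{j-1})},\qquad D=C(\lambda^{-2}+M\lambda^{-1}).$$

If some $Z_j$ exceeded $2D$, then $Z_j^2\lesssim j(Z_j-Z_{j-1})$ for all later $j$. This contradicts Lemma 6. Hence $Z_j\le2D$ for all $j$, which gives
$$\iint|u|^2\frac\lambda\rho\lesssim\lambda^{-1}+M.$$
As $\lambda\to\infty$, $\lambda/\rho\to1$ pointwise. Fatou's lemma gives (3.2), and this proves (a).

In case (b), $y(t)=\|u(t)\|_2$ never vanishes, by uniqueness. By (2.7), $y\ge y(t)/2$ on $[t,t+c_0^4y(t)^{-4}]$. So (3.2) gives $CM\ge\frac14c_0^4\,y(t)^{-2}$ for all $t\geq 0$. Thus $y$ is bounded below by a positive constant, which contradicts (3.2). ∎

## 4. The upper bound in Theorem 2

Let $0<2\ell<\limsup\varepsilon^2\log T_+(\varepsilon f)$. We must show $\mathcal E\le32/\ell$. Let $\varepsilon\to0$ along a sequence on which $T_+(\varepsilon f)>\varepsilon^{-2}e^{2\ell/\varepsilon^2}$.

We fix three objects independent of $\varepsilon$. Constants may depend on them.

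- A nonzero $b\in C_c^\infty(\mathbb R^3\setminus\{0\})$. Put $B=\int|\xi||b|^2d\xi$.
- A positive nondecreasing $g\in C^1[0,\ell]$.
- A real $\chi\in C_c^\infty([0,\ell))$ with $\chi(0)=1$. Put $Q=4\big((\chi^2)'\big)^2$.

**Step 1: the test function.** Let $\lambda_s=\varepsilon^{-1}e^{s/\varepsilon^2}$ and $t_0=\varepsilon^{-3}$. Define $z$ and $\rho$ by (3.1) with $\lambda=\lambda_0=\varepsilon^{-1}$. Set
$$\eta=\chi\big(\varepsilon^2\log(\varepsilon\rho)\big)^4,\qquad\Theta=g(0)\Psi_{\lambda_0}+\int_0^\ell g'(s)\Psi_{\lambda_s}\,ds,$$
$$\phi_1=\varepsilon^2\eta h\Theta\quad(t\ge0),\qquad\phi_2=\varepsilon\eta\,\mathcal M[b]\quad(t\ge t_0).$$
Both functions are supported in $t<T_+$. Space-time integrals in this section are over $\{t>0,\ \eta>0\}$. We have
$$\operatorname{Re}\Theta\approx|\Theta|\approx\rho^{-1},\qquad|\nabla\Theta|\lesssim r|z|^{-1/2}\rho^{-2},\qquad\iint\rho^{-5}\lesssim\varepsilon^{-2},$$
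$$\rho^{-1}|\nabla\eta|+|\partial_t\eta|+|\Delta\eta|+|\nabla h\cdot\nabla\eta|\lesssim\varepsilon^2\eta^{1/2}\rho^{-2}.$$
On the support $\Gamma$ of $\phi_2$, we have $r\approx t\approx|z|\approx\rho$. Since $t\geq t_0$ there, $|\phi_2|\lesssim\varepsilon\eta t^{-3/2}\lesssim\varepsilon^{1/2}\operatorname{Re}\phi_1$.

Apply (2.9) to $\phi_1$ from time $0$ and to $\phi_2$ from time $t_0$, and add. The data term of $\phi_1$ is $O(\varepsilon^4)$. By (2.7) and (2.4), $u(t_0)=\varepsilon\mathcal M[\hat f_+](t_0)+o(\varepsilon)$ in $L^2$. Also $\eta=1+o(1)$ on the support of $\mathcal M[b](t_0)$. So the data term of $\phi_2$ is $\varepsilon^2\big(\operatorname{Im}\int\hat f_+\bar b+o(1)\big)$.

Let $F=L\phi_1+\mathbf 1_{t>t_0}L\phi_2$. The inequality $|u||F|-w|u|^2\le|F|^2/4w$, valid for $w>0$, gives
$$-\operatorname{Im}\int\hat f_+\bar b\le\Big(\frac14+o(1)\Big)\|F\|_*^2+o(1),\qquad\|F\|_*^2:=\varepsilon^{-4}\iint\frac{|F|^2}{\eta h\operatorname{Re}\Theta}.\tag{4.1}$$

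**Step 2: error terms.** The main parts of $F$ are
$$F_1=2\varepsilon^2h\nabla\eta\cdot\nabla\Theta,\qquad F_2=2\varepsilon\mathbf 1_{t>t_0}\nabla\eta\cdot\nabla\mathcal M[b].$$
The remainder $F-F_1-F_2$ has three kinds of terms.

- The term $2\varepsilon^2\eta\nabla h\cdot\nabla\Theta$ has squared norm $O(\varepsilon^2)$, as in (3.3).
- The terms containing $\partial_t\eta$, $\Delta\eta$ or $\nabla h\cdot\nabla\eta$ are $O(\varepsilon^4\eta^{1/2}\rho^{-3})$. Their squared norm is $O(\varepsilon^4\iint\rho^{-5})=O(\varepsilon^2)$.
- The term $\varepsilon\eta L\mathcal M[b]$ on $\Gamma$ is $O(\varepsilon\eta t^{-7/2})$, by (2.1) and (V). Its squared norm is $O(\varepsilon^{-2}t_0^{-2})=O(\varepsilon^4)$.

The integrand of $\|F_1\|_*^2$ is $O(\varepsilon^4|z|^{-1}\rho^{-3})$. Its integral over $\Gamma$ is $O(\varepsilon^2)$. Outside the region
$$\Omega=\{|z|\le\varepsilon r^2\}$$
it is $O(\varepsilon^3\rho^{-5})$, with integral $O(\varepsilon)$. For small $\varepsilon$ we have $\Gamma\subset\Omega$. Thus, up to an error of norm $o(1)$, $F$ is the sum of the disjointly supported functions $F_1\mathbf 1_{\Omega\setminus\Gamma}$ and $F_2$.

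**Step 3: main terms.** Write $s=\varepsilon^2\log(\varepsilon r)$, so $ds=\varepsilon^2dr/r$. On $\Omega$ we have $\rho/r=1+o(1)$ and $h=1+o(1)$.

On $\Omega$, Lemma 5 gives $r\operatorname{Re}\Psi_{\lambda_{s'}}\ge1-o(1)$ whenever $\lambda_{s'}^2\le\varepsilon r^2$. This covers $0\le s'\le s-\frac12\varepsilon^2\log(1/\varepsilon)$. The other $\Psi_{\lambda_{s'}}$ have positive real part. So $r\operatorname{Re}\Theta\ge g(s)-o(1)$, and uniformly on $\Omega\cap\{\eta>0\}$,
$$\frac{|\nabla\eta|^2}{\eta h\operatorname{Re}\Theta}\le\frac{\varepsilon^4}r\Big(\frac{Q(s)}{g(s)}+o(1)\Big).\tag{4.2}$$

On $\Gamma$ we have $\partial_r\mathcal M[b]=\mathcal M[i|\xi|b]+O(t^{-5/2})$. By (2.2), the integral of $|\partial_r\mathcal M[b]|^2$ over $t>t_0$ and $\omega\in S^2$ is at most $(B+o(1))/2r^2$. Hence (4.2) gives
$$\|F_2\|_*^2\le2B\int_0^\ell\frac Qg\,ds+o(1).\tag{4.3}$$

For $F_1$, (3.1) gives
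$$r\partial_r\Theta=\frac2\pi\int_0^\infty m(k)e^{-itk^2}J(kr)\,dk,\qquad J(y)=\cos y-\frac{\sin y}y,$$
where $m(k)=g(0)e^{-\lambda_0^2k^2}+\int_0^\ell g'(s')e^{-\lambda_{s'}^2k^2}ds'$. Since $|\partial_r\Theta|$ is even in $t$, Plancherel's theorem in $t$ yields
$$\int_0^\infty|r\partial_r\Theta|^2dt=\frac2\pi\int_0^\infty m(k)^2J(kr)^2\frac{dk}k=\frac1\pi\int_{1/r}^\varepsilon m(k)^2\frac{dk}k+O(1).$$
The last step uses three facts: $J(y)=O(y^2)$ near $0$; $J(y)^2=\frac12+\frac12\cos2y+O(1/y)$ for $y\ge1$; and $m$ is decreasing with $m\lesssim e^{-k^2/\varepsilon^2}$.

Now $m(1/\lambda_{s'})\to g(s')$ boundedly for $0<s'\le\ell$. Substituting $k=1/\lambda_{s'}$ gives, uniformly for $0\le s\le\ell$,
$$\int_0^\infty|r\partial_r\Theta|^2dt=\frac1{\pi\varepsilon^2}\Big(\int_0^sg^2+o(1)\Big).$$
With (4.2), this gives
$$\|F_1\mathbf 1_\Omega\|_*^2\le16\int_0^\ell\frac{Q(s)}{g(s)}\Big(\int_0^sg^2\Big)ds+o(1).\tag{4.4}$$

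**Step 4: optimization.** From (4.1), (4.3) and (4.4),
$$-\operatorname{Im}\int\hat f_+\bar b\le\int_0^\ell\frac{Q(s)}{g(s)}\Big(\frac B2+4\int_0^sg^2\Big)ds.$$
For $0<\beta<(2B\ell)^{-1/2}$, choose
$$g(s)=\frac{\beta B/2}{1-2\beta^2Bs}.$$
Then $g=\beta\big(\frac B2+4\int_0^sg^2\big)$, so the right side equals $\beta^{-1}\int_0^\ell Q$.

Let $\chi^2$ approach $1-s/\ell$ in $H^1$, so that $\int Q\to4/\ell$. Then let $\beta\to(2B\ell)^{-1/2}$. Since the phase of $b$ is arbitrary,
$$\Big|\int\hat f_+\bar b\Big|\le\Big(\frac{32}\ell\int|\xi||b|^2d\xi\Big)^{1/2}.$$
By duality and (2.4), $\mathcal E\le32/\ell$. ∎

## 5. The general lower bound

Let $u_1=e^{-itH}f$ and $\mathcal DF(t)=-i\int_0^te^{-i(t-s)H}F(s)\,ds$. For $\beta\in\{\frac12,1\}$ define
$$\|w\|_{X_T}=\sup_{0\le t\le T}\langle t\rangle^{1/2}\|w(t)\|_{L^{3,\infty}},$$
$$\|v\|_{Y_\beta}=\sup_{0\le t\le T}\Big(\langle t\rangle^{\frac12-\frac\beta4}\|v(t)\|_{12/5}+\langle t\rangle^{\frac12+\frac\beta4}\|v(t)\|_4\Big).$$
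The norm $Y_\beta$ suits functions spread over the single length scale $t^\beta$. By interpolation, $\|v\|_{X_T}\lesssim\|v\|_{Y_\beta}$. By (2.3) and (2.5), $\|u_1\|_{Y_1}\le C$ uniformly in $T$.

**Lemma 7.** Uniformly in $T$,
$$\|\mathcal D(vw)\|_{X_T}\lesssim\|v\|_{X_T}\Big(\|w\|_{X_T}+\int_0^T\|w\|_{X_s}\frac{ds}{\langle s\rangle}\Big)\lesssim\log(2+T)\|v\|_{X_T}\|w\|_{X_T},\tag{5.1}$$
$$\|\mathcal D(vw)\|_{X_T}\lesssim\|v\|_{Y_\beta}\|w\|_{X_T}.\tag{5.2}$$

*Proof.* The weak-type form of (2.3) and Hölder's inequality give
$$\|\mathcal D(vw)(t)\|_{L^{3,\infty}}\lesssim\int_0^t(t-s)^{-1/2}\|v(s)\|_{L^{3,\infty}}\|w(s)\|_{L^{3,\infty}}ds.$$
This proves (5.1). It also handles, with no logarithm, the case $t\le2$ and the part $s\ge t/2$.

For (5.2), normalize both norms to $1$. Let $I$ be $t^{1/2}$ times the Duhamel integral over $[0,t/2]$. By Hölder's inequality,
$$\|vw(s)\|_{L^{4/3,\infty}}\lesssim\langle s\rangle^{-1+\beta/4},\qquad\|vw(s)\|_{L^{12/7,\infty}}\lesssim\langle s\rangle^{-1-\beta/4}.$$
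For any $S>0$, split $I=I_1+I_2$ into the parts $s<S$ and $s\geq S$. With $N=S^{\beta/4}t^{-1/4}$, (2.3) gives
$$\|I_1\|_{L^{4,\infty}}\lesssim N,\qquad\|I_2\|_{L^{12/5,\infty}}\lesssim N^{-1}.$$
Given $y>0$, choose $S$ so that $N=y^{1/4}$. Then
$$|\{|I|>y\}|\lesssim(N/y)^4+(Ny)^{-12/5}=2y^{-3}.\qquad∎$$

For $T<T_+$, let $N(T)=\|u-\varepsilon u_1\|_{X_T}$. This is continuous and vanishes at $T=0$. Since $u-\varepsilon u_1=\mathcal D|u|^2$, Lemma 7 gives
$$N\le C\varepsilon^2+C\varepsilon N+C\log(2+T)N^2.$$
For small $\varepsilon$, a continuity argument gives $N\le4C\varepsilon^2$ as long as $\varepsilon^2\log(2+T)\le c$. By (2.8), $\liminf\varepsilon^2\log T_+\ge c>0$.

## 6. The sharp lower bound for radial data

Let $V$ and $f$ be radial, so that $\hat f_+$ is radial. Fix $0<\ell<32/\mathcal E$ and put $T=e^{2\ell/\varepsilon^2}$. We prove $T_+>T$ for small $\varepsilon$. Constants may depend on $f$, $V$ and $\ell$.

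Since $\ell<32/\mathcal E$, the equation
$$a(s)=\frac{\mathcal E}{8\pi}+\frac\pi4\int_0^sa^2\tag{6.1}$$
has a smooth solution on $[0,\ell]$.

Below, $R$ runs over powers of $2$. Choose a real radial $\varphi\in C_c^\infty(\{\frac12<|x|<2\})$ with $\sum_{R\in2^{\mathbb Z}}\varphi(x/R)=1$ for $x\neq0$. Put $\psi_R=|x|^{-2}\varphi(x/R)$. Then
$$\hat\psi_R(\xi)=R\hat\psi_1(R\xi),\qquad\sum_{R\in2^{\mathbb Z}}\hat\psi_R(\xi)=\sqrt{\pi/2}\,|\xi|^{-1}.\tag{6.2}$$
For $t\le T$ set $a_R=a(\varepsilon^2\log R)$ and
$$W_R=-ia_R\mathcal M[\hat\psi_R],\qquad W=\sum_{1\le R\le\sqrt t}W_R,\qquad P=\mathcal D\big(|u_1|^2+\varepsilon^2|W|^2\big).$$
Thus $W=-i\mathcal M[A(t,\cdot)]$, where $A=\sum_{1\le R\le\sqrt t}a_R\hat\psi_R$ satisfies
$$|A|+|\xi||\nabla_\xi A|\lesssim\min\big(|\xi|^{-1}(1+|\xi|)^{-1},\sqrt t\big).\tag{6.3}$$
In particular, $W=0$ for $t<1$, $|W|\lesssim\min(t^{-1/2}r^{-1},t^{-1})$, and $\|W\|_{X_T}\lesssim1$.

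**Lemma 8.** For each $0<\delta\le1$ there is $C_\delta$ such that, for all small $\varepsilon$,
$$P-W=v_1+v_2+e,\qquad\|v_1\|_{Y_1}+\|v_2\|_{Y_{1/2}}\le C_\delta,\qquad\|e\|_{X_T}\le C\delta.$$

*Proof.* **Step 1: simplifying the source.** By approximation and multiplication by a constant near $1$, choose a radial $b\in C_c^\infty(\mathbb R^3\setminus\{0\})$ with
$$\|b-\hat f_+\|_2<\delta^2,\qquad\|b\|_\infty\le C,\qquad\int|b|^2|\xi|^{-1}d\xi=\mathcal E.$$
Let $U=\mathbf 1_{t\ge t_\delta}\mathcal M[b]$. Take $t_\delta\geq1$ so large that $U$ is supported in $t\le r^2$, and $\|u_1-U\|_2\le\delta^2$ for $t\ge t_\delta$.

Interpolating with $\|u_1-U\|_\infty\lesssim t^{-3/2}$ gives $\|(u_1-U)\mathbf 1_{t\ge t_\delta}\|_{Y_1}\lesssim\delta$. By (5.2), replacing $|u_1|^2$ by $|U|^2$ on $t\ge t_\delta$ changes $P$ by $O(\delta)$ in $X_T$. The function $|u_1|^2$ is bounded in $L^1\cap L^2$, so (2.3) gives $\|\mathcal D(\mathbf 1_{t<t_\delta}|u_1|^2)\|_{Y_1}\le C_\delta$.

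Let $\theta$ be a smooth function of $r/\sqrt t$, equal to $0$ for $r\le\sqrt t$ and to $1$ for $r\ge2\sqrt t$. Then $\|(1-\theta)W\|_{Y_{1/2}}\lesssim1$. By (5.2), inserting $\theta$ in front of $|W|^2$ changes $P$ by $O(\varepsilon^2)$ in $X_T$. It therefore suffices to treat $\mathcal D\mu$ in place of $P$, where
$$\mu=|U|^2+\varepsilon^2\theta|W|^2.$$

**Step 2: dyadic pieces.** The function $\mu$ is supported in $1\le t\le r^2$. Write $\mu=\sum_{R\ge1}\mu_R$ with $\mu_R=\varphi(x/R)\mu$, and put $P_R=\mathcal D\mu_R$. By (6.3),
$$R^2\|\mu_R(t)\|_\infty+R^3\|\nabla\mu_R(t)\|_\infty\le\frac{C\varepsilon^2}{t+R}\mathbf 1_{t\le4R^2}+\frac{C_\delta}R\mathbf 1_{t\le C_\delta R}.\tag{6.4}$$
The integral of the right side over $[0,T]$ is at most $C_\delta$. So unitarity, (2.5) and (2.3) give
$$\|P_R(t)\|_q\le C_\delta R^{-2+3/q}\quad(2\le q\le6),\qquad\|P_R(t)\|_\infty\le C_\delta Rt^{-3/2}\quad(t\ge8R^2).\tag{6.5}$$
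Also $\|W_R\|_2\lesssim R^{-1/2}$ and $\|W_R\|_\infty\lesssim Rt^{-3/2}$.

Let $K$ be large. By these bounds, the terms of $\mathcal D\mu$ and $W$ with $R>\sqrt t/K$ sum to a function of $Y_{1/2}$ norm at most $C_{\delta,K}$. The terms with $R\le\min(K,\sqrt t/K)$ sum to a function of $Y_1$ norm at most $C_{\delta,K}$.

**Step 3: the middle scales.** For $K<R\le\sqrt t/K$ we claim
$$\|P_R(t)-W_R(t)\|_2\le\tau R^{-1/2},\qquad\tau=C\varepsilon^2+C_\delta K^{-1/4}.\tag{6.6}$$

We first compute $\int\mu\,dt$ for $R/2\le r\le2R$. By (2.2), $|U|^2$ contributes exactly $\mathcal E/(8\pi r^2)$ when $K$ is large. With $k=r/2t$, the other term contributes
$$\frac{\varepsilon^2}{2r^2}\int\theta\,|kA|^2\frac{dk}k.$$
Here $\theta=0$ for $k\le1/2r$ and $\theta=1$ for $k\ge2/r$. By (6.3), the part of the integral outside $2/r\le k\le1$ is $O(1)$. Inside that range, (6.2) gives
$$kA=\sqrt{\pi/2}\;a\big(\varepsilon^2\log(1/k)\big)+O\big(\varepsilon^2+k+(kr)^{-1/2}\big).$$
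The three errors come from the Lipschitz variation of $a$, the missing scales below $1$, and the missing scales above $\sqrt t$. Integrating and using (6.1), we obtain
$$\int_0^{4R^2}\mu_R(s,x)\,ds=\big(a_R+O(\varepsilon^2)\big)\psi_R(x).\tag{6.7}$$

Now $P_R(t)=-ie^{-itH}\int_0^{4R^2}e^{isH}\mu_R(s)\,ds$. By (2.5), $\|(e^{isH}-1)\mu_R\|_2\lesssim\sqrt s\,\|\nabla\mu_R\|_2$. So (6.4) and (6.7) give
$$\|P_R(t)+ia_Re^{-itH}\psi_R\|_2\le(C\varepsilon^2+C_\delta R^{-1/2})R^{-1/2}.$$
Next, $\|e^{is\Delta}\psi_R\|_\infty\lesssim R^{-2}(1+s/R^2)^{-3/2}$ and $V\in L^{4/3}$. Duhamel's formula and the Strichartz estimates give
$$\|(e^{-itH}-e^{it\Delta})\psi_R\|_2\lesssim\|Ve^{is\Delta}\psi_R\|_{L^{8/5}L^{4/3}}\lesssim R^{-3/4}.$$
Finally, (2.1) gives $\|e^{it\Delta}\psi_R-\mathcal M[\hat\psi_R]\|_2\lesssim K^{-2}R^{-1/2}$. This proves (6.6).

**Step 4: summation.** Let $G$ be the sum of $P_R-W_R$ over the middle scales, and let $y>0$. By the $L^\infty$ bounds, the terms with $R\le c_\delta yt^{3/2}$ sum to at most $y/2$. By (6.6), the other terms have total $L^2$ norm at most $C_\delta\tau(yt^{3/2})^{-1/2}$. Chebyshev's inequality gives
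$$|\{|G(t)|>y\}|\le C_\delta\tau^2t^{-3/2}y^{-3}.$$
Hence $\|G\|_{X_T}\le C_\delta\tau^{2/3}$. This is at most $\delta$ if $K$ is large and $\varepsilon$ is small. ∎

We now finish the proof of Theorem 2. Lemma 8 with $\delta=1$ gives $\|P\|_{X_T}\lesssim1$. Since $|P|^2-|W|^2=\operatorname{Re}\big[(P-W)\overline{(P+W)}\big]$, Lemmas 7 and 8 give
$$\varepsilon^2\|\mathcal D(|P|^2-|W|^2)\|_{X_T}\le C_\delta\varepsilon^2+C\delta.$$
As $\delta$ is arbitrary, the left side tends to $0$ with $\varepsilon$.

Write $u=\varepsilon u_1+\varepsilon^2(P+w)$. Then
$$w=\mathcal D\Big[2\varepsilon\operatorname{Re}\big(\bar u_1(P+w)\big)+\varepsilon^2\big(|P|^2-|W|^2\big)+\varepsilon^2\operatorname{Re}\big(\bar w(2P+w)\big)\Big].$$
For $t\le T$ with $t<T_+$, the function $y(t)=\|w\|_{X_t}$ is continuous, since $w\in C_tL^2\cap L^\infty_{t,\rm loc}L^4$. Also $y(0)=0$. As long as $y\le1$, Lemma 7 gives
$$y(t)\le o(1)+C\varepsilon^2\int_0^ty(s)\frac{ds}{\langle s\rangle}.$$
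Since $\varepsilon^2\log\langle T\rangle$ is bounded, Gronwall's inequality gives $y=o(1)$, which closes the bootstrap. By (2.8), $T_+>T$. Letting $\ell\uparrow32/\mathcal E$ completes the proof. ∎

## 7. Proof of Theorem 3

Now $V=0$ and $n\geq1$ is arbitrary. Put
$$m=\frac2{p-1},\qquad a_1=n-m=n+2-2p',\qquad a_2=\frac n2-\frac1p.$$
Then $a_1<a_2$ if $p<p_S$, and $a_1=a_2$ if $p=p_S$.

### 7.1. Part (a)

**Existence for $p>p_L$.** If $n\ge3$ and $p>n/(n-2)$, then
$$u=-\big(m(n-2-m)\big)^{1/(p-1)}|x|^{-m}$$
is a stationary distributional solution in $L^p_{\rm loc}$. In the remaining cases $p>p_S$, and $d=\frac{n(p-1)}{2(p+1)}$ satisfies $d<1<pd$. Strauss's contraction [S] in the norm $\sup_t\langle t\rangle^d\|u(t)\|_{p+1}$ then gives global solutions for small Schwartz data.

**Test functions.** Let $z=1+it$, $\rho=(|z|^2+r^4)^{1/4}$ and $\zeta=r^2/4z$. For $0<a<n/2$, put $\alpha=a/2$, $\kappa=(n-a)/2$, and
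$$K(\zeta)=\int_0^1e^{-\sigma\zeta}\sigma^{\alpha-1}(1-\sigma)^{\kappa-1}d\sigma,\qquad\Psi^a=z^{-\alpha}K(\zeta).$$
For real $z>0$, the substitution $z+s=z/\sigma$ gives
$$\Psi^a=\int_0^\infty s^{\kappa-1}(z+s)^{-n/2}e^{-r^2/4(z+s)}ds.$$
So $\partial_z\Psi^a=\Delta\Psi^a$, and by analytic continuation $L\Psi^a=0$.

Kummer's asymptotics [DLMF, 13.7.2] give, for $\operatorname{Re}\zeta\ge0$ and $|\zeta|\ge1$,
$$K(\zeta)=\Gamma(\alpha)\zeta^{-\alpha}+O\big(|\zeta|^{-\alpha-1}+|\zeta|^{-\kappa}e^{-\operatorname{Re}\zeta}\big).$$
The same holds for $-K'$ with $\alpha+1$ in place of $\alpha$. Hence, with $\nu=1+a-n/2$,
$$|\Psi^a|\lesssim\rho^{-a},\qquad|\nabla\Psi^a|\lesssim\rho^{-a-1}\Big(1+(\rho^2/|z|)^\nu e^{-\rho^2/4|z|^2}\Big).\tag{7.1}$$

Call $a>0$ *admissible* if $a\le\frac14$ when $n=1$, $a\le\frac35$ when $n=2$, $a\le1$ when $n=3$, and $a<2$ when $n\ge4$. For $n\le5$, the critical value $n/2-1/p_S$ is admissible. It equals $0.219\ldots$, $0.585\ldots$ and $1$ for $n=1,2,3$, and it is less than $2$ for $n=4,5$.

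**Lemma 9.** If $a$ is admissible, then $\operatorname{Re}\Psi^a\gtrsim\rho^{-a}$. If $n\ge6$, then $\operatorname{Re}\Psi^2\gtrsim r^2\rho^{-4}$.

*Proof.* Write $\Psi^a=(r/2)^{-a}G(\zeta)$, where
$$G(\zeta)=\zeta^\alpha K(\zeta)=\int_0^\zeta e^{-s}s^{\alpha-1}(1-s/\zeta)^{\kappa-1}ds.$$
Let $a$ be admissible, so $\alpha<1$. In the closed right half-plane, $\operatorname{Re}G\gtrsim|\zeta|^\alpha$ near $0$, and $G\to\Gamma(\alpha)$ at infinity. So it suffices to show $\operatorname{Re}G>0$ for $\zeta\ne0$.

Suppose $n\ge3$, so $\kappa\ge1$. The function $G_0(\zeta)=\int_0^\zeta e^{-s}s^{\alpha-1}ds$ satisfies
$$|\Gamma(\alpha)-G_0(\zeta)|=\Big|e^{-\zeta}\int_0^\infty e^{-s}(s+\zeta)^{\alpha-1}ds\Big|<\Gamma(\alpha).$$
Hence $\operatorname{Re}G_0>0$. If $\kappa=1$, then $G=G_0$. If $\kappa>1$, then
$$G(\zeta)=(\kappa-1)\int_0^1G_0(\sigma\zeta)(1-\sigma)^{\kappa-2}d\sigma.\tag{7.2}$$
In both cases $\operatorname{Re}G>0$.

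Suppose $n\le2$, so $\alpha<\kappa<1$. By the minimum principle and conjugation, it suffices to take $\zeta=iy$ with $y>0$. If $y\le1$, set $s=i\tau$. The integrand then has argument $\pi\alpha/2-\tau\in(-\pi/2,\pi/2)$.

If $y\ge1$, deform the path to the rays $[0,\infty)$ and $iy+[0,\infty)$. On the first ray, $|(1+is/y)^{\kappa-1}-1|\le s$. The second ray contributes at most $y^{\alpha-\kappa}\Gamma(\kappa)$ in modulus. Since $0.88\le\Gamma\le1$ on $[1,2]$,
$$\operatorname{Re}G\ge\Gamma(\alpha)-\Gamma(\alpha+1)-\Gamma(\kappa)\ge\frac{0.88}\alpha-1-\frac1\kappa>0.$$
Here we used $\alpha\le\frac18$, $\kappa\ge\frac38$ for $n=1$, and $\alpha\le0.3$, $\kappa\ge0.7$ for $n=2$.

Finally let $n\ge6$ and $a=2$. Then (7.2) holds with $G_0=1-e^{-\zeta}$, and $\operatorname{Re}G_0\ge\frac12|G_0|^2$. Since $G\to1$ at infinity, this gives $\operatorname{Re}G\gtrsim\min(|\zeta|^2,1)$, which implies the claim. ∎

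**Nonexistence for $p\le p_L$.** Suppose $u\ne0$ is a solution on $\mathbb R\times\mathbb R^n$. Define $R=2^j$, $\chi_j$ and $A_j$ as in Section 3, with $\lambda=1$. Set
$$Z_j^a=\iint|u|^p\chi_j^{2p'}\operatorname{Re}\Psi^a,\qquad N_j=\iint_{A_j}|u|^p\chi_j^{2p'}.$$
By (7.1),
$$|L(\chi_j^{2p'}\Psi^a)|\lesssim\mathbf 1_{A_j}\chi_j^{2p'/p}R^{-a-2}\omega,\qquad\omega=1+(R^2/|z|)^\nu e^{-R^2/4|z|^2}.$$
Note that $\nu p'-1=(a-a_2)p'$. The exponential cuts off times $|t|\ll R$, so $\iint_{A_j}\omega^{p'}\lesssim R^{n+2}\Lambda$, where
$$\Lambda=1\ \ (a<a_2),\qquad\Lambda=j\ \ (a=a_2),\qquad\Lambda=R^{(a-a_2)p'}\ \ (a>a_2).$$
Testing the equation and using Hölder's inequality, we get
$$(Z_j^a)^p\lesssim R^{-a}N_j\,(R^{a_1-a}\Lambda)^{p-1}.\tag{7.3}$$
For admissible $a$, Lemma 9 gives $R^{-a}N_j\lesssim Z_j^a-Z_{j-1}^a$, and $Z^a_j>0$ for large $j$. The same statements hold for $a=0$, with $\Psi^0=1$ and $\Lambda=1$.

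*Case $p<p_L$.* If $a_1\le0$, take $a=0$. Otherwise take an admissible $a\in(a_1,a_2)$. One exists: for $n\le5$, $a_2$ lies below the critical value, and for $n\geq6$, $a_1<2<a_2$. Then $(Z_j^a)^p\lesssim Z_j^a-Z_{j-1}^a$, contradicting Lemma 6.

*Case $p=p_S$, $n\le5$.* Take $a=a_1=a_2$. Then $(Z_j^a)^p\lesssim j^{p-1}(Z_j^a-Z_{j-1}^a)$. For $n\ge3$ we have $p\le2$, and this contradicts Lemma 6.

For $n\le2$, Lemma 6 gives $Z_j^a\lesssim j^{(p-2)/(p-1)}=o(j)$. In these dimensions there is an admissible $a'>a$. Applying (7.3) with $a'$ gives, for large $j$,
$$1\lesssim(Z_j^{a'})^p\lesssim R^{-a}N_j\lesssim Z_j^a-Z_{j-1}^a.$$
So $Z_j^a\gtrsim j$, a contradiction.

*Case $p=n/(n-2)$, $n\ge6$.* Take $a=2$. Then $\omega\lesssim1$ and $p'=n/2$. By Lemma 9,
$$\iint_{A_j}R^{-4p'}(\operatorname{Re}\Psi^2)^{1-p'}\lesssim R^{-4}\iint_{A_j}r^{2-n}\lesssim1.$$
Hölder's inequality with weight $\operatorname{Re}\Psi^2$ gives $(Z_j^a)^p\lesssim Z_j^a-Z_{j-1}^a$. This again contradicts Lemma 6. ∎

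### 7.2. Part (b)

Here $a_1\ge0$ and $\beta:=m-n/2>0$. Test the equation with $\big(\chi(t/R^2)\chi(r/R)\big)^{2p'}$ and use Young's inequality. For $R\ge1$ with $2R^2<T_+$, this gives
$$\int_0^{R^2}\!\!\int_{|x|\le R}|u|^p\lesssim R^{a_1}+\varepsilon\|f\|_1\lesssim R^{a_1}.\tag{7.4}$$

Choose $b\in C_c^\infty$ with $\int\hat f\bar b=1$, and let $I(t)=\int u\,\overline{\mathcal M[b]}\,dx$. Put $t_0=K\varepsilon^{-1/\beta}$, with $K$ a large constant. The local theory [T] gives
$$\|u(t)-\varepsilon e^{it\Delta}f\|_2\lesssim\varepsilon(\varepsilon t^{\beta/2})^{p-1}$$
as long as $\varepsilon t^{\beta/2}$ is small. Since $\varepsilon t_0^{\beta/2}\to0$, (2.1) gives $I(t_0)=\varepsilon(1+o(1))$.

By (2.1) and Young's inequality,
$$|I'(t)|\lesssim t^{-n/2}\int_{|x|\le Ct}\big(|u|^p+t^{-2}|u|\big)dx\lesssim t^{-n/2}\int_{|x|\le Ct}\big(|u|^p+t^{-2p'}\big)dx.$$
Suppose $S\ge t_0$ and $T_+>C_1S^2$, with $C_1$ large. For $t_0\le S'\le S$, (7.4) with $R\approx S'$ gives
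$$\int_{S'}^{2S'}|I'|\,dt\lesssim(S')^{a_1-n/2}=(S')^{-\beta}.$$
Summing dyadically, $|I(t)-I(t_0)|\lesssim t_0^{-\beta}=K^{-\beta}\varepsilon$ on $[t_0,2S]$. For $K$ large, $|I|\ge\varepsilon/2$ there.

Hölder's inequality now gives $\int_{|x|\le Ct}|u|^pdx\gtrsim\varepsilon^pt^{n-np/2}$. Integrating over $[S,2S]$ and using (7.4) once more,
$$\varepsilon^pS^{n+1-np/2}\lesssim S^{a_1},\qquad\text{that is,}\qquad S^{p\beta-1}\lesssim\varepsilon^{-p}.$$
Here $p\beta-1=\frac{\gamma(p)}{2(p-1)}>0$. Also $p/(p\beta-1)>1/\beta$, so $\varepsilon^{-p/(p\beta-1)}\geq t_0$ for small $\varepsilon$. Taking $S$ to be a large multiple of $\varepsilon^{-p/(p\beta-1)}$ gives a contradiction. Hence $T_+\lesssim\varepsilon^{-4p(p-1)/\gamma(p)}$. ∎

## References

[A] S. Agmon, *Spectral properties of Schrödinger operators and scattering theory*, Ann. Scuola Norm. Sup. Pisa 2 (1975).

[B] J. Bourgain, *Estimations de certaines fonctions maximales*, C. R. Acad. Sci. Paris 301 (1985).

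[BBC] I. Bejenaru, V. Borges, T. Chan, *Transference theory for the trilinear restriction estimate and an application to the quadratic NLS in 3D*, arXiv:2610.22237.

[DLMF] *NIST Digital Library of Mathematical Functions*, Chapter 13.

[GH] J. Ginibre, N. Hayashi, *Almost global existence of small solutions to quadratic nonlinear Schrödinger equations in three space dimensions*, Math. Z. 219 (1995).

[GHW] P. Germain, Z. Hani, S. Walsh, *Nonlinear resonances with a potential: multilinear estimates and an application to NLS*, IMRN (2015).

[GLS] Z. Guo, N. Liu, L. Song, *Global solutions to 3D quadratic nonlinear Schrödinger-type equation*, arXiv:2409.10804.

[GMS] P. Germain, N. Masmoudi, J. Shatah, *Global solutions for 3D quadratic Schrödinger equations*, IMRN (2009).

[GMT] M. Grira, H. Miyazaki, S. Tayachi, *Threshold for the existence of scattering states for inhomogeneous nonlinear Schrödinger equations without gauge invariance*, arXiv:2609.06404.

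[GNT] S. Gustafson, K. Nakanishi, T.-P. Tsai, *Global dispersive solutions for the Gross–Pitaevskii equation in two and three dimensions*, Ann. Henri Poincaré 8 (2007).

[GS] M. Goldberg, W. Schlag, *Dispersive estimates for Schrödinger operators in dimensions one and three*, Comm. Math. Phys. 251 (2004).

[HN] N. Hayashi, P. Naumkin, *On the quadratic nonlinear Schrödinger equation in three space dimensions*, IMRN (2000).

[II] M. Ikeda, T. Inui, *Small data blow-up of $L^2$ or $H^1$-solution for the semilinear Schrödinger equation without gauge invariance*, J. Evol. Equ. 15 (2015).

[ISW] M. Ikeda, M. Sobajima, K. Wakasa, *Blow-up phenomena of semilinear wave equations and their weakly coupled systems*, J. Differential Equations 267 (2019).

[IW] M. Ikeda, Y. Wakasugi, *Small-data blow-up of $L^2$-solution for the nonlinear Schrödinger equation without gauge invariance*, Differential Integral Equations 26 (2013).

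[J] F. John, *Blow-up of solutions of nonlinear wave equations in three space dimensions*, Manuscripta Math. 28 (1979).

[KT] M. Keel, T. Tao, *Endpoint Strichartz estimates*, Amer. J. Math. 120 (1998).

[MS] H. Miyazaki, M. Sobajima, *Threshold for the existence of scattering states for nonlinear Schrödinger equations without gauge invariance*, arXiv:2503.07983.

[PS] F. Pusateri, A. Soffer, *Bilinear estimates in the presence of a large potential and a critical NLS in 3d*, arXiv, March 2020.

[S] W. Strauss, *Nonlinear scattering theory at low energy*, J. Funct. Anal. 41 (1981).

[Su] B. Su, *Global solutions for systems of quadratic nonlinear Schrödinger equations in 3D*, arXiv:2311.07802.

[T] Y. Tsutsumi, *$L^2$-solutions for nonlinear Schrödinger equations and nonlinear groups*, Funkcial. Ekvac. 30 (1987).

[W] X. Wang, *Global solution for the 3D quadratic Schrödinger equation of $Q(u,\bar u)$ type*, arXiv:1611.05124.

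[ZH] Y. Zhou, W. Han, *Life-span of solutions to critical semilinear wave equations*, arXiv:1103.3758.
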